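\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newenvironment{remark}{\medskip\noindent{\bfseries Remark:}}{\par\medskip}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\CSP}{\#\mathrm{CSP}}

\title{\textbf{A Complexity Dichotomy for Graph Homomorphisms\\ with Arbitrary Vertex and Edge Weights}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cai and Govorov extended Lov\'asz's theorem on the function $\hom(\cdot,H)$ to graphs $H$ with arbitrary vertex and edge weights in a field of characteristic $0$. We classify the complexity of all these functions. For every such $H$, directed or undirected, $\hom(\cdot,H)$ is either P-time computable, or \#P-hard even on simple graphs of bounded degree. The same holds for weighted relational structures of any arity, and for algebraic weights the criterion is decidable. The known dichotomies for graph homomorphisms and for \#CSP do not cover vertex weights that may cancel, and such cancellation does create new tractable cases. We show that it can be removed by a finite, local reduction of $H$. After this reduction, Lov\'asz's theorem applied to a power of $H$ yields a gadget with nonzero determinant, from which we recover the equality relation.
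\end{abstract}

\section{Introduction}

The homomorphism function $G\mapsto\hom(G,H)$ goes back to Lov\'asz~\cite{Lov67}. In its weighted form~\cite{FLS07}, the target $H$ has vertex weights $\alpha$ and edge weights $\beta$, and
\[
\hom(G,H)=\sum_{\phi\colon V(G)\to V(H)}\ \prod_{v\in V(G)}\alpha(\phi(v))\prod_{uv\in E(G)}\beta(\phi(u),\phi(v)).
\]
Two basic questions about this function are what it says about $H$, and how hard it is to compute. Cai and Govorov~\cite{CG19} answered the first for arbitrary weights in a field of characteristic $0$: it determines $H$ up to twin reduction and isomorphism. Their main application was to make dichotomy theorems effective. We answer the second question in the same generality. A simplified form of our result is as follows.

\begin{theorem}\label{thm:intro}
Let $H$ be a directed or undirected graph with arbitrary vertex and edge weights in a field of characteristic $0$. Then either $\hom(\cdot,H)$ is P-time computable, or there is a $\Delta$ such that it is \#P-hard on simple graphs of maximum degree at most $\Delta$. For algebraic weights the criterion is decidable.
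\end{theorem}

For undirected graphs, dichotomies were proved for $0$-$1$ edge weights by Dyer and Greenhill~\cite{DG00}, and then for nonnegative~\cite{BG05}, real~\cite{GGJT10} and complex~\cite{CCL13} edge weights. Directed graphs are covered by the dichotomies for counting constraint satisfaction problems (\#CSP) of Bulatov~\cite{Bul13}, Dyer and Richerby~\cite{DR13}, and, for complex weights, Cai and Chen~\cite{CC17}. Lin~\cite{Lin21} treated instances in which all degrees are multiples of a fixed integer. Liu and Meng~\cite{LM26} recently proved that the criterion of~\cite{CC17} is decidable. Hardness on simple graphs of bounded degree was proved for undirected $H$, with nonnegative weights by Govorov, Cai and Dyer~\cite{GCD20}, and with complex edge weights and unit vertex weights by Cai and Govorov~\cite{CG20}. To our knowledge, no dichotomy for arbitrary vertex weights was known, even for undirected graphs with real weights.

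It may seem that a vertex weight is just a unary constraint, so that~\cite{CC17} applies. However, a unary constraint may be omitted or repeated, while a vertex weight is applied exactly once at every vertex. This changes the complexity. Let $V(H)=\{0,1\}\times\{1,-1\}$ and
\[
\alpha(i,\epsilon)=\epsilon^i/2,\qquad \beta((i,\epsilon),(i',\epsilon'))=\epsilon\epsilon'(1-ii').
\]
This graph is twin-free. With unit vertex weights its partition function is \#P-hard, since on graphs with all edges doubled it counts independent sets, up to a power of $2$. With the weights $\alpha$, summing over $\epsilon$ forces $i$ to be the parity of the degree. So $\hom(G,H)$ is $1$ if the vertices of odd degree form an independent set, and $0$ otherwise. In general the effective weight of a vertex is a sum of exponentials in its degree, and a cancellation at one vertex can cause further cancellations at its neighbors.

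The proof has three steps. First we sort the vertices of the input by local data and shrink their domains, until no cancellation of this kind is forced. Next we show that each remaining sort has a two-terminal gadget with a nonsingular matrix. This is the main step. The determinant of a gadget is a linear function of its values on a power of $H$, and the theorem of~\cite{CG19} controls such linear functions. Finally we use these gadgets to simulate an ordinary \#CSP, to which the hardness theorem of~\cite{CC17} applies.

Several ideas come from earlier work. Vertex weights that depend on the degree modulo an integer appear in~\cite{GGJT10,CCL13}. Interpolating an equality from long paths goes back to~\cite{DG00}. Cycles of nonsingular edge gadgets are used to bound the degree in~\cite{GCD20,CG20}, and~\cite{CG20} finds such gadgets by a Vandermonde argument for the undirected targets considered there. Our contribution is a reduction that applies to every weighted structure, a proof that a nonsingular gadget always exists after it, and the resulting passage to \#CSP.

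\section{Preliminaries}\label{sec:prelim}

We let $\N=\{0,1,\ldots\}$, $[k]=\{1,\ldots,k\}$ and $0^0=1$. We may assume that the field $\F$ is generated by the weights. It is then a finite extension of some $\Q(t_1,\ldots,t_m)$, and we represent its elements in a fixed basis over this subfield. Arithmetic and linear algebra take polynomial time, in $\F$ and in each fixed finite extension. Such a field has finitely many roots of unity, and we denote their number by $N$. All reductions are P-time Turing reductions, written $\le$.

A \emph{language} consists of finitely many \emph{sorts} $\sigma$, each with a nonempty finite domain $D_\sigma$, and finitely many named functions $f\colon D_{\sigma_1}\times\cdots\times D_{\sigma_r}\to\F$ with $r\ge1$. An \emph{instance} $G$ is a finite set of sorted variables together with a multiset of constraints $f(x_1,\ldots,x_r)$ that respect the sorts. A \emph{weighted structure} $H$ is a language with a vertex weight $\alpha(a)\in\F$ for each domain element $a$. We put
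\begin{equation}\label{eq:hom}
\hom(G,H)=\sum_\phi\ \prod_x\alpha(\phi(x))\prod_{f(x_1,\ldots,x_r)\in G}f(\phi(x_1),\ldots,\phi(x_r)),
\end{equation}
where $\phi$ ranges over all assignments. A weighted graph has one sort and one binary function. In the undirected case this function is symmetric, and the edges of $G$ are oriented arbitrarily.

The \emph{degree} of a variable is its number of occurrences. An instance is \emph{simple} if no variable occurs twice in one constraint, and no two constraints of arity at least $2$ have the same set of variables. For graphs this means that the underlying undirected graph is simple.

A \emph{port} is a pair $j=(f,i)$ of a function and one of its positions. Let $P_\sigma$ be the set of ports of sort $\sigma$. The \emph{degree vector} $d\in\N^{P_\sigma}$ of a variable counts its occurrences at each port. We write $e_j$ for the unit vectors, $\mathbf 1_Q=\sum_{j\in Q}e_j$, and $r^d=\prod_jr_j^{d_j}$. The \emph{slice} $f_j(a)$ is the function obtained from $f$ by fixing position $i$ to $a$. Two elements of a sort are \emph{twins} if their slices are equal at every port. Merging twins and adding their weights does not change (\ref{eq:hom}), and neither does deleting an element of weight $0$.

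A \emph{gadget} $K$ is an instance in which some variables are labeled. It defines a function $K_H$ of the labeled variables: in (\ref{eq:hom}), we sum only over the unlabeled variables, and use only their vertex weights. The \emph{product} of two gadgets identifies variables with equal labels, and multiplies the functions. A gadget is \emph{simple} if it is a simple instance and each constraint of arity at least $2$ contains an unlabeled variable. Simple gadgets are closed under products and under removing labels.

Now let $\Gamma$ be a set of functions on a single finite domain $D$. Then $\CSP(\Gamma)$ is the problem (\ref{eq:hom}) with $\alpha=1$. Given an instance with variables $x_1,\ldots,x_n$, let $F^{[t]}(x_1,\ldots,x_t)$ be the product of its constraints, summed over $x_{t+1},\ldots,x_n$. For $t\ge2$ and $x,y\in D^{t-1}$, write $x\sim_ty$ if the rows $F^{[t]}(x,\cdot)$ and $F^{[t]}(y,\cdot)$ are nonzero and proportional. An operation $m\colon D^3\to D$ is \emph{Mal'tsev} if $m(a,b,b)=m(b,b,a)=a$ for all $a,b$. It \emph{preserves} a relation if the relation is closed under applying $m$ coordinatewise. We use two conditions, which also make sense for infinite $\Gamma$.
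\begin{itemize}
\item[(C1)] For every instance and every $t$, the relation $\sim_t$ has at most $|D|$ classes.
\item[(C2)] One Mal'tsev operation preserves the relations $\sim_t$ of all instances.
\end{itemize}
The \emph{Cai--Chen criterion} is the conjunction of the conditions Block Orthogonality, Type Partition and Mal'tsev of~\cite{CC17}. We need only the following facts about it.

\begin{theorem}[\cite{CC17}]\label{thm:CC}
Let $\Gamma$ be a finite set of functions with algebraic values. If $\Gamma$ satisfies the Cai--Chen criterion, then {\rm(C1)} and {\rm(C2)} hold and $\CSP(\Gamma)$ is P-time computable. Otherwise $\CSP(\Gamma)$ is \#P-hard.
\end{theorem}

\begin{theorem}[\cite{LM26}]\label{thm:LM}
It is decidable whether a given finite set of functions with algebraic values satisfies the Cai--Chen criterion.
\end{theorem}

\section{Our results}

In Section~\ref{sec:main} we associate with each weighted structure $H$ a set $\Gamma_H$ of functions on a finite domain. All but finitely many of these functions are unary. Our Main Theorem is the following.

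\begin{theorem}\label{thm:main}
Let $H$ be a weighted structure over a field of characteristic $0$. If $\Gamma_H$ satisfies {\rm(C1)} and {\rm(C2)}, then $\hom(\cdot,H)$ is P-time computable. Otherwise there is a $\Delta$ such that $\hom(\cdot,H)$ is \#P-hard on simple instances of degree at most $\Delta$.
\end{theorem}

\begin{theorem}\label{thm:decide}
Given a weighted structure $H$ with algebraic weights, one can compute a finite $\Gamma_0\subseteq\Gamma_H$ with the following property. If $\Gamma_0$ satisfies the Cai--Chen criterion, then $\hom(\cdot,H)$ is P-time computable. Otherwise it is \#P-hard on simple instances of bounded degree.
\end{theorem}

Together with Theorem~\ref{thm:LM}, these give Theorem~\ref{thm:intro}. With unit vertex weights, Theorem~\ref{thm:main} extends the bounded degree hardness of~\cite{CG20} to directed graphs and to all of \#CSP.

\begin{corollary}
For finite $\Gamma$, if $\CSP(\Gamma)$ is \#P-hard, then it is \#P-hard on simple instances of bounded degree.
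\end{corollary}

Note that the equality relation is not assumed to belong to $\Gamma$.

\section{The Vandermonde Argument and interpolation}

We use the following fact~\cite[Corollary 4.2]{CG19}, which is called there the \emph{Vandermonde Argument}. Suppose that $\sum_{i\in I}c_i\prod_jb_{ij}^{\ell_j}=0$ for all exponents $0\le\ell_j<|I|$. Then for each vector $b$, the sum of the $c_i$ with $(b_{ij})_j=b$ is zero. It follows that distinct \emph{characters} of a commutative monoid are linearly independent. Here a character is a multiplicative map to $\F$ that sends the identity to $1$. It may take the value $0$.

An \emph{exponential polynomial} on $\Z^P$ is a finite sum $\omega(d)=\sum_rc_rr^d$ with $c_r\in\F$ and $r\in(\F^*)^P$.

\begin{lemma}\label{lem:exp}
Let $d\in\Z^P$, $Q\subseteq P$ and $M\ge1$.
\begin{enumerate}
\item An exponential polynomial that vanishes on $d+M\N^Q$ vanishes on $d+M\Z^Q$.
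\item If a product of exponential polynomials vanishes on $d+N\N^Q$, then one of the factors vanishes on $d+N\Z^Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $n\mapsto\omega(d+Mn)$ is a linear combination of characters of $\Z^Q$, and these remain distinct on $\N^Q$. This proves the first part. For $M=N$ their bases lie in $\{x^N:x\in\F^*\}^Q$, which is torsion-free by the choice of $N$. The group algebra of a torsion-free abelian group has no zero divisors.
\end{proof}

In particular, an exponential polynomial in one variable that is nonzero at $0$ is nonzero at some positive integer. This applies to a nonempty sum $\sum_iz_i^t$ with all $z_i\ne0$, because $\F$ has characteristic~$0$.

Let $\mathcal G$ be a set of functions $X\to\F$, where $X=D^r$. A \emph{monomial} is an expression $\mu(g)=\prod_{x\in X}g(x)^{u_x}$ with $u\in\N^X$. We say that $\mathcal G$ \emph{dominates} $g$ if any two monomials that agree on every member of $\mathcal G$ also agree on $g$. The first part of the next lemma is standard interpolation.

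\begin{lemma}\label{lem:dom}
\begin{enumerate}
\item If $\{g_1,\ldots,g_k\}$ dominates $g$, then $\CSP(\Gamma\cup\{g\})\le\CSP(\Gamma\cup\{g_1,\ldots,g_k\})$ for every finite $\Gamma$.
\item Every $\mathcal G$ has a finite subset that dominates all the functions dominated by $\mathcal G$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $g$ occurs $n$ times in an instance, its value is $\sum_\mu c_\mu\mu(g)$, where $\mu$ ranges over the polynomially many monomials of degree $n$. Replacing $g$ by $\prod_ig_i^{\ell_i}$ gives the value $\sum_\mu c_\mu\prod_i\mu(g_i)^{\ell_i}$. By the Vandermonde Argument, polynomially many such values determine the sum of the $c_\mu$ over each class of monomials that agree on all $g_i$. We find these sums by solving a linear system. Since $\mu(g)$ is constant on each class, this proves the first part.

For the second part we may treat the members of $\mathcal G$ with a given support $Y$ separately. Whether two monomials agree on such a member $g$ depends only on $Y$ and the lattice $L(g)=\{u\in\Z^Y:g^u=1\}$. So it suffices to show that the intersection of all these lattices is a finite intersection. Choose a finite intersection $L_0$ of least rank. Then each $L_0\cap L(g)$ has finite index in $L_0$, so $g^u$ is a root of unity for every $u\in L_0$. Hence every $L(g)$ contains $NL_0$. There are only finitely many lattices between $NL_0$ and $L_0$.
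\end{proof}

\section{Vertex weights that depend on the degree}\label{sec:systems}

Merging two elements with proportional slices produces a weight that depends on the degree. We therefore use a model that is closed under this operation.

A \emph{system} $S$ is a language together with the following data for each sort $\sigma$.
\begin{itemize}
\item A set $\A_\sigma\subseteq\N^{P_\sigma}$ of \emph{admissible} degree vectors. It is closed under adding vectors in $N\N^{P_\sigma}$, and membership of $d$ depends only on $\supp d$ and on $d\bmod N$.
\item An exponential polynomial $\omega_a$ on $\Z^{P_\sigma}$ for each $a\in D_\sigma$.
\end{itemize}
An instance or gadget is \emph{admissible} if all its unlabeled variables have admissible degree vectors. Its value is defined as before, except that an unlabeled variable with degree vector $d$ and value $a$ has weight $\omega_a(d)$. A weighted structure is a system in which all vectors are admissible and $\omega_a$ is the constant $\alpha(a)$.

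A port $j\in P_\sigma$ is \emph{full} if $f_j(a)$ is not the zero function for any $a\in D_\sigma$. A vector $d\in\A_\sigma$ is \emph{faithful} if
\begin{itemize}
\item[(F1)] every port in $\supp d$ is full;
\item[(F2)] for all distinct $a,b\in D_\sigma$, there is a $j\in\supp d$ such that $f_j(a)$ and $f_j(b)$ are not proportional;
\item[(F3)] $\omega_a(d)\ne0$ for all $a\in D_\sigma$.
\end{itemize}
A system is \emph{reduced} if every sort has a faithful vector.

\begin{lemma}\label{lem:reduce}
For every weighted structure $H$ there is a reduced system $S$ such that:
\begin{enumerate}
\item given an instance of $H$, one can in P-time either conclude that its value is $0$, or produce an admissible instance of $S$ with the same value;
\item every admissible instance of $S$ becomes an instance of $H$ with the same value by a fixed renaming of sorts and functions.
\end{enumerate}
\end{lemma}
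\begin{proof}
Start with $H$. Suppose that a sort $\sigma$ of the current system has no faithful vector, and let $Q$ be its set of full ports. We show that every variable $x$ of sort $\sigma$ can give up one element of its domain. Let $d\in\A_\sigma$ be its degree vector.

(a) Suppose $d_j>0$ for some $j\notin Q$. Fix $a$ with $f_j(a)=0$. Assignments with $x=a$ contribute nothing. For each $j\notin Q$ we create a sort with domain $D_\sigma\setminus\{a\}$, ports $P_\sigma$, and admissible set $\{d'\in\A_\sigma:d'_j>0\}$.

(b) Suppose $\supp d\subseteq Q$, and there are $a\ne b$ and $r\in(\F^*)^Q$ with $f_j(b)=r_jf_j(a)$ for all $j\in Q$. Changing $x$ from $a$ to $b$, one occurrence at a time, multiplies the product of the constraints by $r^d$. We create a sort with domain $D_\sigma\setminus\{b\}$, ports $Q$, and admissible set $\A_\sigma\cap\N^Q$. In this sort the weight of $a$ is $\omega_a(d)+r^d\omega_b(d)$.

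(c) Suppose $\supp d\subseteq Q$, and there is no such pair. Then every vector in $d+N\mathbf 1_Q+N\N^Q$ is admissible and satisfies (F1) and (F2). None is faithful, so $\prod_a\omega_a$ vanishes on this set. By Lemma~\ref{lem:exp}, some $\omega_a$ vanishes on $d+N\Z^Q$. For this residue class we create a sort with domain $D_\sigma\setminus\{a\}$, ports $Q$, and admissible set $\A_\sigma\cap(d+N\Z^Q)$.

All weights not mentioned are unchanged. We replace $\sigma$ by these finitely many sorts, and discard those with an empty domain. An instance with a variable that belongs to a discarded sort has value $0$.

Each function is replaced by its restrictions, one for each way of choosing, at each of its ports of sort $\sigma$, a new sort that has this port. Thus a port of any sort may split into several ports, or disappear. We compose the weights and admissibility conditions of all sorts with the map that adds up the degrees over the copies of each old port. The result is again a system.

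An admissible old instance is converted by choosing a case for each variable of sort $\sigma$. An admissible new instance is converted back by forgetting these choices. In both directions the value is preserved, as we see by shrinking the domains one variable at a time.

Other sorts may lose their faithful vectors in this step. However, each step replaces one sort by finitely many strictly smaller ones, and leaves the other domains unchanged. If $n_i$ is the number of sorts of size $i$, then $(\ldots,n_2,n_1)$ decreases lexicographically. So the process stops, and the final system is reduced.
\end{proof}

\section{A nonsingular gadget}\label{sec:gadget}

We first need Lov\'asz's theorem in the form given in~\cite{CG19}. It is stated there for graphs. The proof carries over to structures, and we include it for completeness.

\begin{lemma}\label{lem:lovasz}
Let $V$ be a twin-free weighted structure with nonzero vertex weights. Every function of a tuple of variables that is invariant under the automorphisms of $V$ is a linear combination of functions of simple gadgets.
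\end{lemma}
\begin{proof}
Extend a given assignment of the tuple to an assignment $\eta$ of a larger set of labeled variables, so that $\eta$ takes every value sufficiently often. Suppose that $K_V(\psi)=K_V(\eta)$ for all simple gadgets $K$. We claim that $\psi=g\circ\eta$ for an automorphism $g$.

For each element $c$, the pigeonhole principle gives a large set $X_c$ of labeled variables on which $\eta$ equals $c$ and $\psi$ has a constant value $s(c)$. A \emph{probe} consists of a port $j$ and a tuple $\bar c$ of elements for the other positions. To apply it to an unlabeled variable $v$, we add a constraint with $v$ at port $j$ and with unused variables from the sets $X_{c_i}$ at the other positions. If $v$ has value $b$, this contributes the factor $f_j(b)(\bar c)$ under $\eta$, and $f_j(b)(s(\bar c))$ under $\psi$. Call the vectors of these factors, over all probes, the $\eta$-profile and the $\psi$-profile of $b$. The $\eta$-profiles within a sort are distinct, because $V$ is twin-free.

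Take one unlabeled variable, and apply each probe any bounded number of times. By the Vandermonde Argument, the elements whose $\psi$-profile is the $\eta$-profile of $b$ have total weight $\alpha(b)\ne0$. By counting there is exactly one such element $g(b)$, and $g$ is a bijection that preserves vertex weights.

Next take a gadget with one constraint, and probe all its unlabeled variables. The same argument shows that the constraint has equal values under $(\eta,\bar b)$ and $(\psi,g(\bar b))$, for every $\bar b$. If all its variables are unlabeled, this says that $g$ preserves the function. So $g$ is an automorphism. If exactly one variable $z$ is labeled, it then says that $\psi(z)$ and $g(\eta(z))$ have the same slice at that port. The claim follows from twin-freeness.

Thus simple gadgets separate $\eta$ from every assignment outside its orbit. Their span is an algebra of invariant functions, so it contains the indicator of this orbit. Now remove the additional labels. We obtain the indicator of the orbit of the given assignment, multiplied by a positive integer and by a product of vertex weights. This factor is nonzero.
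\end{proof}

\begin{corollary}\label{cor:simplify}
Let $V$ be as above. Let $K$ be a gadget in which each constraint has at most one occurrence of a labeled variable. Evaluate $K$ with weight $1$ in place of $\alpha$ at its unlabeled variables. The resulting function is a linear combination of functions $K'_V$, where each $K'$ is simple and has the same degree vectors as $K$ at the labeled variables.
\end{corollary}
\begin{proof}
Replace each occurrence of an unlabeled variable $v$ by a new variable $v'$. Attach the function $[v=v']/\alpha(v')$ to each such pair, and $1/\alpha(v)$ to each $v$. These functions are invariant, so we can expand them by Lemma~\ref{lem:lovasz}.
\end{proof}

The function $[v=v']/\alpha(v')$ is a contractor in the sense of~\cite{LS09}. It cannot be used directly in a reduction, since $n$ copies expand into exponentially many instances. We use it only to prove that one suitable gadget exists.

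\begin{lemma}\label{lem:gadget}
Let $\sigma$ be a sort of a reduced system $S$. There is a simple admissible gadget $F$ with two labeled variables of sort $\sigma$, whose degree vectors we denote by $\delta^-$ and $\delta^+$, such that the matrix $F_S$ is nonsingular, the vector $\delta=\delta^-+\delta^+$ is admissible, and $\omega_a(\delta)\ne0$ for all $a\in D_\sigma$.
\end{lemma}
\begin{proof}
Let $D_\sigma=[k]$, and let $W$ be the $k$-th power of $S$. Its domains are the sets $D_\tau^k$, its functions and weights are products over the $k$ coordinates, and its admissible sets are those of $S$. Slices in $W$ are tensor products of slices in $S$. Two tensor products of nonzero vectors are proportional only if their factors are. So a faithful vector $d_\tau$ of a sort $\tau$ of $S$ is also faithful in $W$. We regard permutations of $[k]$ as elements of $D_\sigma^k$, and write $\iota$ for the identity. For an admissible gadget $K$ with two labeled variables of sort $\sigma$,
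\begin{equation}\label{eq:det}
\det K_S=\sum_\pi\sgn(\pi)K_W(\iota,\pi).
\end{equation}

\medskip\noindent\emph{Step 1: We turn $W$ into a weighted structure $V$.}
For an element $a$ of $W$ of sort $\tau$, let $Q_a=\{j:f_j(a)\ne0\}$. We can write
\begin{equation}\label{eq:expand}
[d\in\A_\tau]\,[\supp d\subseteq Q_a]\,\omega_a(d)=\sum_r\alpha(a,r)\,r^d\qquad(d\in\N^{P_\tau}),
\end{equation}
with distinct $r\in\F^{P_\tau}$ supported in $Q_a$ and with all $\alpha(a,r)\ne0$. Indeed $[d_j=0]=0^{d_j}$, and the indicator of a residue class modulo $N$ is an exponential polynomial. The elements of $V$ are these pairs $(a,r)$, with weights $\alpha(a,r)$. A function of $V$ is the function of $W$, multiplied by $r_j$ for each argument $(a,r)$, where $j$ is the port of that argument. If $K$ has degree vectors $d_i$ at its labeled variables, then
\begin{equation}\label{eq:VW}
K_V\big((a_i,r_i)_i\big)=
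\begin{cases}
K_W\big((a_i)_i\big)\prod_ir_i^{d_i}&\text{if $K$ is admissible,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}

Call $(a,r)$ \emph{strong} if $\supp r=Q_a$. Every $a$ occurs in a strong element. To see this, note that $\supp d_\tau\subseteq Q_a$ and $\omega_a(d_\tau)\ne0$. By Lemma~\ref{lem:exp}, $\omega_a(d)\ne0$ for some $d\in d_\tau+N\mathbf 1_{Q_a}+N\N^{Q_a}$. At this $d$, only strong elements contribute to (\ref{eq:expand}).

A strong element $(a,r)$ has no twin. For if $(a',r')$ has the same slices, then evaluating them on strong elements gives $r_jf_j(a)=r'_jf_j(a')$ in $W$ for all $j$. Now (F1) and (F2) give $a'=a$, and then $r'=r$. This argument uses only strong elements. So we may repeatedly merge twins and delete elements of weight $0$, without ever touching a strong element. Afterwards Lemma~\ref{lem:lovasz} applies to $V$, and (\ref{eq:VW}) still holds for strong arguments.

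\medskip\noindent\emph{Step 2: There is a simple admissible gadget $G$ with one labeled variable, of degree vector $d\in\A_\sigma$, such that $G_W(\iota)\ne0$ and $\omega_\iota(d)\ne0$.}
Let $E$ be the set of strong elements $(\iota,r)$, and fix $u\in E$. For each $j\in Q_\iota$, the slice $f_j(u)$ in $V$ is nonzero, so $\sum_bf_j(u)(b)^t\ne0$ for some $t\ge1$. By Corollary~\ref{cor:simplify}, some simple gadget uses the port $j$ at its labeled variable and is nonzero at $u$. Let $G'$ be the product of these gadgets, and let $O$ be the orbit of $u$.

By Lemma~\ref{lem:lovasz}, $\mathbf 1_OG'_V$ is a linear combination of simple gadgets whose labeled variable uses every port in $Q_\iota$. Also
\[
\sum_{v\in E}\alpha(v)\mathbf 1_O(v)G'_V(v)=|E\cap O|\,\alpha(u)G'_V(u)\ne0.
\]
So one of these gadgets $G$ has $\sum_{v\in E}\alpha(v)G_V(v)\ne0$. Let $d$ be its degree vector at the labeled variable. By (\ref{eq:VW}), $G$ is admissible and $G_W(\iota)\ne0$. Hence $\supp d=Q_\iota$, and only strong elements contribute to (\ref{eq:expand}) for $\iota$ at $d$. The nonzero sum therefore equals $[d\in\A_\sigma]\,\omega_\iota(d)\,G_W(\iota)$, as required.

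\medskip\noindent\emph{Step 3: We separate the terms of the determinant.}
Let $\mathcal M$ be the monoid of simple admissible gadgets with labeled variables $x,y$ of sort $\sigma$, whose degree vectors $d_x,d_y$ are both $0$ modulo $N$. Let $\pi\ne\iota$ be a permutation and let $\rho\in(\F^*)^{P_\sigma}$. We claim that the identity
\begin{equation}\label{eq:bad}
K_W(\iota,\pi)=\rho^{d_x+d_y}K_W(\iota,\iota)
\end{equation}
cannot hold for all $K\in\mathcal M$.

Suppose it does. Choose a full port $j$ at which the slices of $\iota$ and $\pi$ are not proportional. Take strong elements $(\iota,r)$ and $(\pi,r')$, and let $A$ and $B$ be their slices in $V$ at $j$, divided by $r_j$ and $r'_j$ respectively. Then $A$ and $B$ are nonzero and not proportional. Let $\mathcal N=\{(m_1,m_2)\in\N^2:N\mid m_1+m_2\}$. For $m,n\in\mathcal N$, form a gadget with two tuples $b_1,b_2$ of unlabeled variables. It has $m_i$ constraints on $x$ and $b_i$, and $n_i$ constraints on $y$ and $b_i$, with $x$ and $y$ always at port $j$. Expand it by Corollary~\ref{cor:simplify}. By (\ref{eq:VW}), the terms outside $\mathcal M$ vanish on strong arguments, and (\ref{eq:bad}) applies to the others. We get
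\[
\sum_{b_1,b_2}A(b_1)^{m_1}A(b_2)^{m_2}B(b_1)^{n_1}B(b_2)^{n_2}
=\sum_{b_1,b_2}\big(\rho_jA(b_1)\big)^{m_1+n_1}\big(\rho_jA(b_2)\big)^{m_2+n_2}.
\]
Both sides are sums of characters of $\mathcal N\times\mathcal N$. In characteristic $0$, each character on the left must occur on the right, where all have the form $\chi(m)\chi(n)$. Hence
\[
A(b_1)^{m_1}A(b_2)^{m_2}=B(b_1)^{m_1}B(b_2)^{m_2}
\]
for all $b_1,b_2$ and all $m\in\mathcal N$. Fix $b_1$ with $A(b_1)\ne0$ and take $m=(N-1,1)$. This shows that $A$ is a multiple of $B$, a contradiction.

\medskip\noindent\emph{Step 4: We choose the gadget.}
Take $G$ and $d$ from Step 2. For $K\in\mathcal M$, put
\[
\Lambda(K)=\omega_\iota(d+d_x+d_y)\det K_S.
\]
By (\ref{eq:det}), $\Lambda$ is a linear combination of characters $K\mapsto r^{d_x+d_y}K_W(\iota,\pi)$ of $\mathcal M$, with $r\in(\F^*)^{P_\sigma}$. By Step 3, those with $\pi\ne\iota$ differ from those with $\pi=\iota$. The terms with $\pi=\iota$ add up to $\omega_\iota(d)\ne0$ at the identity of $\mathcal M$. By linear independence of characters, $\Lambda(K)\ne0$ for some $K$.

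Let $F$ be this $K$ with $G$ attached at $x$. Then $\det F_S=G_W(\iota)\det K_S\ne0$. The vector $\delta=d+d_x+d_y$ is admissible, and $\prod_a\omega_a(\delta)=\omega_\iota(\delta)\ne0$.
\end{proof}

Fix such a gadget for each sort, and put $w(a)=\omega_a(\delta)$. We omit the sort from the notation. A \emph{link} from a variable $x$ to a variable $y$ of the same sort adds $\delta^-$ to the degree vector of $x$, adds $\delta^+$ to that of $y$, and contributes the factor $[x=y]/w(x)$. Parallel links and loops are allowed.

\begin{lemma}\label{lem:links}
For each degree bound, evaluating admissible instances with links, whose constraints form a simple instance, reduces to evaluating simple admissible instances of $S$ of bounded degree.
\end{lemma}
\begin{proof}
Replace each of the $\ell$ links by a path of $t\ge2$ copies of $F$. Each junction has degree vector $\delta$. The new instance is simple, admissible and of bounded degree. If we regard $w$ as a diagonal matrix, the path has the matrix $(F_Sw)^tw^{-1}$, which for $t=0$ is the matrix of a link.

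Let $Z(t)$ be the value obtained with these matrices. By the Jordan normal form, $Z(t)=\sum_\lambda p_\lambda(t)\lambda^t$ for all $t\ge0$. Here $\lambda$ ranges over the products of $\ell$ eigenvalues of the matrices $F_Sw$, and each $p_\lambda$ is a polynomial of degree $O(\ell)$. There are polynomially many $\lambda$, and all are nonzero. So $Z$ satisfies a known linear recurrence of polynomial order that can be run backwards. This gives $Z(0)$ from polynomially many values with $t\ge2$.
\end{proof}

\section{Proof of Main Theorem}\label{sec:main}

Let $S$ be the reduced system of Lemma~\ref{lem:reduce}. For an element $a$ of $S$, we again write $Q_a=\{j:f_j(a)\ne0\}$. Choose a positive multiple $M$ of $N$ such that
\[
\omega_a(\delta+Me_j)\ne0\quad\text{and}\quad\omega_a(\delta+M\delta^+)\ne0
\]
for all sorts, and all their elements $a$ and ports $j$. This is possible because the product of these quantities is an exponential polynomial in $M/N$ that is nonzero at $0$. We pass to a finite extension of $\F$ that contains the group $U$ of $M$-th roots of unity, and elements $s_j(a)$ with
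\begin{equation}\label{eq:s}
s_j(a)^M=\omega_a(\delta+Me_j)/w(a).
\end{equation}

The domain of $\Gamma_H$ is the disjoint union of the sets $D_\sigma\times U^{P_\sigma}$. Its functions are
\begin{align*}
\hat f\big((a_1,\zeta^1),\ldots,(a_r,\zeta^r)\big)&=f(a_1,\ldots,a_r)\prod_{i=1}^rs_{(f,i)}(a_i)\,\zeta^i_{(f,i)}&&\text{for each function $f$ of $S$,}\\
h_d(a,\zeta)&=[\supp d\subseteq Q_a]\ \omega_a(d)\prod_j\big(s_j(a)\zeta_j\big)^{-d_j}&&\text{for each $\sigma$ and $d\in\A_\sigma$.}
\end{align*}
They are zero on arguments of the wrong sort.

Given an admissible instance of $S$, replace each $f$ by $\hat f$, and apply $h_d$ to each variable with degree vector $d$. The factors $s_j\zeta_j$ cancel. So the value is only multiplied by a known power of $M$, and by Lemma~\ref{lem:reduce},
\begin{equation}\label{eq:upper}
\hom(\cdot,H)\le\CSP(\Gamma_H),
\end{equation}
where $h_d$ is specified by writing $d$ in unary. The next lemma is a converse for finite subsets.

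\begin{lemma}\label{lem:simulate}
For every finite $\Gamma\subseteq\Gamma_H$ there is a $\Delta$ such that $\CSP(\Gamma)$ reduces to $\hom(\cdot,H)$ on simple instances of degree at most $\Delta$.
\end{lemma}
\begin{proof}
We first create a supply of spare occurrences. A \emph{pendant} at a variable $x$ and a port $j=(f,i)$ consists of $L$ copies of one constraint $\hat f$, with $x$ at position $i$ and distinct new variables elsewhere. Here $L$ is a positive multiple of $M$. Summing over the new variables gives a function $v_j(a)$ of the value $(a,\zeta)$ of $x$. If $j\notin Q_a$ then $v_j(a)=0$. Otherwise $v_j(a)$ is a nonempty sum of $L$-th powers of nonzero numbers, and so is the product of all such $v_j(a)$. We fix $L$ so that this product is nonzero.

Let $\kappa(a)=\omega_a(\delta+M\delta^+)/w(a)^{M+1}\ne0$. For $t\ge1$, define
\begin{align*}
\hat f_t&=\hat f\cdot\prod_{i=1}^rv_{(f,i)}(a_i)^t,\\
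h_{d,t}(a,\zeta)&=\omega_a(d+tM\delta^-)\,\kappa(a)^t\prod_j\big(s_j(a)\zeta_j\big)^{-d_j}\prod_{j\in\supp d}v_j(a)^t.
\end{align*}
Each entry of these functions is given by an exponential polynomial in $t$, possibly the zero one, whose value at $t=0$ is the corresponding entry of $\hat f$ or $h_d$. Let $B\ge0$ bound all coordinates of the vectors $d$ with $h_d\in\Gamma$, and put $t_0=M+B$. By Lemma~\ref{lem:exp}, the families $\{\hat f_t:t\ge t_0\}$ and $\{h_{d,t}:t\ge t_0\}$ dominate $\hat f$ and $h_d$. By Lemma~\ref{lem:dom}, applied over the extended field, it suffices to evaluate instances over a fixed finite set of these functions.

Take such an instance. We may assume that every variable occurs and has a consistent sort. Write out each factor $v_j$ as a pendant. Call an occurrence in a constraint $\hat f$ \emph{genuine} if the constraint is not part of a pendant. For a variable $x$, let the vector $o$ count all its occurrences in constraints $\hat f$, and let $h_{d_1,t_1},\ldots,h_{d_k,t_k}$ be the functions $h_{d,t}$ applied to it. The summand depends on the component $\zeta$ of $x$ only through $\zeta^{o-\sum_id_i}$. So the value of the instance is $0$ unless $o\equiv\sum_id_i\pmod M$ at every variable. Assume this holds. Then the components $\zeta$ contribute a known power of $M$.

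\medskip\noindent\emph{Grouping the occurrences.}
We divide the occurrences of $x$ into $k$ \emph{special} groups, with degree vectors $d_1,\ldots,d_k$, and \emph{ordinary} groups, each consisting of $M$ occurrences at one port. For a new variable of a pendant we have $k=0$, and we divide arbitrarily.

For an original variable, the $i$-th special group takes its occurrences from different pendants of $h_{d_i,t_i}$. This is possible since $t_i\ge B$. Now fix a port $j$ that $x$ uses. Suppose it has $g$ genuine occurrences, and that $k'$ of the vectors $d_i$ have $j$ in their support. The number $n$ of occurrences left at $j$ is divisible by $M$, and
\[
n\ge(g+k')(t_0L-B)\ge(g+k')ML.
\]
Give one color to the genuine occurrences, and one color to each pendant. Each color occurs at most $\max(g,L)\le n/M$ times. Sort the occurrences by color, and deal them cyclically into $n/M$ groups. Then no group contains a color twice.

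\medskip\noindent\emph{Building an instance with links.}
Replace each $\hat f$ by $f$, and replace $x$ by one variable for each of its groups. For the $i$-th special group, add $t_i$ new \emph{hub} variables, and put $M$ parallel links from the special variable to each of these hubs. Finally, join all ordinary and hub variables of $x$ in one directed cycle of links.

The degree vectors of the ordinary, hub and special variables are $\delta+Me_j$, $\delta+M\delta^+$ and $d_i+t_iM\delta^-$. They are admissible and bounded. The constraints form a simple instance, because no group has two genuine occurrences, and the constraints of a pendant lie in different groups at the variable to which it is attached.

The links force all variables that replace $x$ to take a common value $a$. An ordinary variable, with its outgoing link on the cycle, contributes $s_j(a)^M$ by (\ref{eq:s}). A hub, with its outgoing link on the cycle and its $M$ parallel links, contributes $\kappa(a)$. So the total weight is
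\[
s(a)^{o-\sum_id_i}\prod_{i=1}^k\omega_a(d_i+t_iM\delta^-)\,\kappa(a)^{t_i}.
\]
This is exactly the factor that $x$ contributes to the given instance, apart from the functions $f$ and the sum over $\zeta$. Hence the two values agree up to the known power of $M$. Lemmas~\ref{lem:links} and~\ref{lem:reduce} complete the reduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Gamma_H$ satisfies (C1) and (C2), then $\CSP(\Gamma_H)$ is P-time computable by Lemma~\ref{lem:alg} in the Appendix, and we apply (\ref{eq:upper}).

Otherwise the failure is witnessed by finitely many instances, since there are only finitely many Mal'tsev operations. These instances use a finite set $\Gamma\subseteq\Gamma_H$. If its values are algebraic, $\CSP(\Gamma)$ is \#P-hard by Theorem~\ref{thm:CC}, and we apply Lemma~\ref{lem:simulate}.

In general, the relations $\sim_t$ of these instances are determined by which entries and $2\times2$ minors of the matrices $F^{[t]}$ vanish. The values of $\Gamma$, and the inverses of the nonzero entries and minors, lie in a ring $R=\Q[t_1,\ldots,t_m,1/q][\theta]$. Here $q$ is a nonzero polynomial, and $\theta$ is a primitive element that is integral over $\Q[t_1,\ldots,t_m,1/q]$. A rational point at which $q\ne0$ extends to a homomorphism $R\to\overline\Q$ that is computable in P-time. The image $\Gamma'$ of $\Gamma$ has the same relations $\sim_t$ on these instances. So $\CSP(\Gamma')$ is \#P-hard by Theorem~\ref{thm:CC}, and $\CSP(\Gamma')\le\CSP(\Gamma)$. Again Lemma~\ref{lem:simulate} applies.
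\end{proof}

\begin{remark}
We use characteristic $0$ in Theorem~\ref{thm:CC}, and whenever we conclude that a positive integer, such as the size of an orbit, is nonzero. We make no claim for fields of finite characteristic, where the theorem of~\cite{CG19} fails.
\end{remark}

\section{Deciding the dichotomy}

\begin{proof}[Proof of Theorem~\ref{thm:decide}]
With algebraic weights, we can test whether an exponential polynomial vanishes on a set $d+M\N^Q$ by collecting equal characters. So the construction of Lemma~\ref{lem:reduce} is effective. The gadgets of Lemma~\ref{lem:gadget} and the integer $M$ are found by searches that are guaranteed to stop. This gives an explicit description of $\Gamma_H$.

Enumerate the functions $h_d$. For each initial segment, compute polynomial equations for the Zariski closure of the monoid that it generates under pointwise multiplication. This is possible because the Zariski closure of a finitely generated semigroup of matrices with algebraic entries is computable~\cite{HOPW18}. Then test whether all $h_d$ satisfy these equations. This is a finite test: the admissible vectors with a given support $Q$ and given residues modulo $M$ form a set $d_0+M\N^Q$, on which the entries of $h_d$ are exponential polynomials.

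By the Vandermonde Argument, the Zariski closure consists exactly of the functions dominated by the segment. So by Lemma~\ref{lem:dom} the test eventually succeeds. Let $\Gamma_0$ consist of this segment and all the $\hat f$. Then $\CSP(\Gamma)\le\CSP(\Gamma_0)$ for every finite $\Gamma\subseteq\Gamma_H$.

If $\Gamma_0$ fails the Cai--Chen criterion, we get hardness from Theorem~\ref{thm:CC} and Lemma~\ref{lem:simulate}. Suppose it satisfies the criterion, so that $\CSP(\Gamma_0)$ is P-time computable. If $\Gamma_H$ satisfies (C1) and (C2), we are done by Theorem~\ref{thm:main}. If not, the proof of that theorem gives a \#P-hard problem that reduces to $\CSP(\Gamma_0)$, and so every \#P function is P-time computable. Then so is $\hom(\cdot,H)$, because the coefficient of each of the polynomially many monomials in the weights of $H$ is a \#P function.
\end{proof}

\begin{remark}
The proof gives no useful bound on $\Delta$ or on the running time of the decision procedure.
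\end{remark}

\section{Appendix: the algorithm}

The algorithm of Cai and Chen~\cite{CC17} is stated for a finite set of algebraic functions. We give a short version of it, to verify that it applies to $\Gamma_H$.

Fix a Mal'tsev operation $m$ on a finite set $D$, and let $R\subseteq D^n$ be preserved by $m$. A \emph{fork} of $R$ is a triple $(i,a,b)$ such that two tuples of $R$, possibly equal, agree before position $i$ and have the entries $a$ and $b$ at position $i$. A \emph{frame} of $R$ is a subset of size at most $2n|D|^2$ with the same forks. Bulatov and Dalmau~\cite{BD06} proved that a frame generates $R$ under $m$. They also showed how to compute in P-time, from a frame of $R$, a frame of its intersection with a constraint of bounded arity preserved by $m$. Constraints $x_i=a$ are preserved, so a frame gives a P-time membership test. The projection of a frame to an initial segment of the coordinates contains a frame of the projection.

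\begin{lemma}\label{lem:alg}
If $\Gamma_H$ satisfies {\rm(C1)} and {\rm(C2)}, then $\CSP(\Gamma_H)$ is P-time computable.
\end{lemma}
\begin{proof}
Let $m$ be given by (C2), and let $R_t$ be the support of $F^{[t]}$. If we insert an unconstrained variable after $x_t$, the relation $\sim_{t+1}$ becomes $R_t\times R_t$. So $m$ preserves $R_t$ for every instance. In particular it preserves the support of each constraint, and we can compute a frame of $R_n$.

Suppose $t\ge2$, and that we have a frame of $R_t$ and a procedure that evaluates $F^{[t]}$. If $R_t$ is empty, the answer is $0$. Otherwise we obtain a frame of its projection $R$ to the first $t-1$ coordinates. On $R$, the relation $\sim_t$ is an equivalence relation preserved by $m$, and we can test it by evaluating two rows. Its set $X$ of classes has size at most $|D|$. Start with the classes that meet the frame, and repeatedly apply $m$ to representatives. Since the frame generates $R$, this finds a representative of every class, together with the Mal'tsev operation induced on $X$.

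Extend the two operations to a Mal'tsev operation on $D\sqcup X$. It preserves $\{(x,[x]):x\in R\}$, and the frame of $R$ together with the representatives gives a frame of this relation. By constraining the last coordinate and projecting it away, we get a frame of each class. In the same way we get a frame of $R_{t-1}$. Indeed, $R_{t-1}$ is the union of the classes whose rows have nonzero sum, and this set of classes is preserved because $R_{t-1}$ is.

For each class, with representative $y$, store an element $a$ with $F^{[t]}(y,a)\ne0$ and the number $c=\sum_bF^{[t]}(y,b)/F^{[t]}(y,a)$. To evaluate $F^{[t-1]}(x)$, find the class of $x$ by membership tests and return $c\,F^{[t]}(x,a)$. If $x$ lies in no class, return $0$. This makes at most one call to $F^{[t]}$, so evaluation takes polynomially many steps at every level. Finally we output $\sum_aF^{[1]}(a)$.

Each value $F^{[t]}(x)$ is an integer polynomial in a fixed finite set of field elements. Its degree and the length of its coefficients are polynomially bounded, since the vectors $d$ are written in unary. Every stored number is a quotient of two such values. Hence the arithmetic also takes polynomial time.
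\end{proof}

\begin{thebibliography}{99}
\bibitem{Bul13} A.~Bulatov. The complexity of the counting constraint satisfaction problem. \emph{J. ACM} 60(5), 2013.
\bibitem{BD06} A.~Bulatov and V.~Dalmau. A simple algorithm for Mal'tsev constraints. \emph{SIAM J. Comput.} 36(1):16--27, 2006.
\bibitem{BG05} A.~Bulatov and M.~Grohe. The complexity of partition functions. \emph{Theoret. Comput. Sci.} 348:148--186, 2005.
\bibitem{CC17} J.-Y.~Cai and X.~Chen. Complexity of counting CSP with complex weights. \emph{J. ACM} 64(3), 2017. arXiv:1111.2384.
\bibitem{CCL13} J.-Y.~Cai, X.~Chen and P.~Lu. Graph homomorphisms with complex values: a dichotomy theorem. \emph{SIAM J. Comput.} 42(3):924--1029, 2013.
\bibitem{CG19} J.-Y.~Cai and A.~Govorov. On a theorem of Lov\'asz that $\hom(\cdot,H)$ determines the isomorphism type of $H$. ITCS 2020. arXiv:1909.03693.
\bibitem{CG20} J.-Y.~Cai and A.~Govorov. Dichotomy for graph homomorphisms with complex values on bounded degree graphs. FOCS 2020. arXiv:2004.06620.
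\bibitem{DG00} M.~Dyer and C.~Greenhill. The complexity of counting graph homomorphisms. \emph{Random Structures Algorithms} 17:260--289, 2000.
\bibitem{DR13} M.~Dyer and D.~Richerby. An effective dichotomy for the counting constraint satisfaction problem. \emph{SIAM J. Comput.} 42(3):1245--1274, 2013.
\bibitem{FLS07} M.~Freedman, L.~Lov\'asz and A.~Schrijver. Reflection positivity, rank connectivity, and homomorphism of graphs. \emph{J. Amer. Math. Soc.} 20:37--51, 2007.
\bibitem{GGJT10} L.~A.~Goldberg, M.~Grohe, M.~Jerrum and M.~Thurley. A complexity dichotomy for partition functions with mixed signs. \emph{SIAM J. Comput.} 39(7):3336--3402, 2010.
\bibitem{GCD20} A.~Govorov, J.-Y.~Cai and M.~Dyer. A dichotomy for bounded degree graph homomorphisms with nonnegative weights. ICALP 2020. arXiv:2002.02021.
\bibitem{HOPW18} E.~Hrushovski, J.~Ouaknine, A.~Pouly and J.~Worrell. Polynomial invariants for affine programs. LICS 2018.
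\bibitem{Lin21} J.~Lin. On the complexity of \#CSP$^d$. ITCS 2021.
\bibitem{LM26} C.~Liu and B.~Meng. From block orthogonality to decidability in complex-weighted counting CSP. arXiv:2608.14845, 2026.
\bibitem{Lov67} L.~Lov\'asz. Operations with structures. \emph{Acta Math. Acad. Sci. Hungar.} 18:321--328, 1967.
\bibitem{LS09} L.~Lov\'asz and B.~Szegedy. Contractors and connectors of graph algebras. \emph{J. Graph Theory} 60(1):11--30, 2009.
\end{thebibliography}

\end{document}
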